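\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Sup-norms of newforms in the depth aspect: the sharp exponent on average}
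\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ run over the powers of a fixed prime $p\ge5$. We show that the sup-norm of an $L^2$-normalized holomorphic newform of level $N=q^2$ and character modulo $q$ has average size $N^{1/12+o(1)}$. In particular, almost all such newforms are $O(N^{1/12+\eps})$, and this exponent cannot be lowered. On compact arithmetic surfaces we obtain the exponent $1/12$ for almost all twists of any fixed form, and $1/6$ for every twist.

The proof treats all twists of a form at once, through a Kakeya-type maximal inequality for $p$-adic oscillatory integrals, which we deduce from decoupling.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a newform of level $N$ on $\GL_2$, or on an indefinite quaternion division algebra over $\Q$, with bounded weight and Laplace eigenvalue. Write $\|f\|_\infty$ for the sup-norm of $f$ divided by its $L^2$-norm for the probability measure on the underlying surface. In weight $\kappa$, both norms refer to $\Im(z)^{\kappa/2}|f(z)|$. The sup-norm problem in the \emph{depth aspect} asks for the size of $\|f\|_\infty$ as $N$ runs over the powers of a fixed prime $p$. The answer depends on the conductor $N_0$ of the character of $f$. We recall the main results.

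\subsubsection*{Upper bounds} The trivial exponent is $1/2$. For Maass newforms one has:
\begin{itemize}
\item the local bound $\|f\|_\infty\ll N^{1/4+\eps}$ on compact surfaces (Marshall \cite{Mar}, 2016), on $\GL_2$ for $N_0\le\sqrt N$ (Saha \cite{Sa2}, 2017), and on $\GL_2$ for square $N$ and any $N_0$ (Comtat \cite{Com}, 2019);
\item $\|f\|_\infty\ll N^{5/24+\eps}$ on compact surfaces for $N_0=1$ (Hu and Saha \cite{HS}, 2020), which is the analogue of the bound of Iwaniec and Sarnak \cite{IS};
\item the same bound on $\GL_2$ for $N=p^{4n}$ (Assing and Toma \cite{AT}, 2024).
\end{itemize}
For $N_0=1$, Fischer \cite{Fis} recently proved the optimal bound for the $L^4$-norm.

\subsubsection*{Lower bounds} On $\GL_2$, peaks of the Whittaker function at $p$ force large values:
\begin{itemize}
\item $\|f\|_\infty\gg N^{1/4-\eps}$ when $N_0=N$ is a square (Templier \cite{Tem}, 2014), with power growth for other highly ramified characters (Saha \cite{Sa1}, 2016);
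\item $\|f\|_\infty\gg N^{1/12-\eps}$ for suitable local components, even when $N_0\le\sqrt N$ (Assing \cite{Ass}, 2019).
\end{itemize}

\medskip

The exponent is thus known for $N_0=N$, where the local bound is attained. For $N_0\le\sqrt N$ a wide gap remains, and one would like to know whether the Whittaker peak of size $N^{1/12}$ gives the true order of magnitude. We show that on average it does.

\medskip

\textbf{Theorem A.} (see Theorem \ref{t:main}) \emph{Fix a prime $p\ge5$ and an integer $\kappa\ge2$. For a large power $q$ of $p$, let $\F_q$ be the set of holomorphic newforms of weight $\kappa$ and level $N=q^2$ whose character has conductor dividing $q$. Then for $0<r\le6$,
$$N^{\frac1{12}-\eps}\ll\Big(\frac1{|\F_q|}\sum_{f\in\F_q}\|f\|_\infty^r\Big)^{1/r}\ll N^{\frac1{12}+\eps}.$$
The bound $\|f\|_\infty\le N^{1/12+\delta}$ fails for a proportion $O(N^{-6\delta+\eps})$ of $\F_q$, while $\|f\|_\infty\gg N^{1/12-\eps}$ holds for a positive proportion.}

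\begin{remark}
The new assertion is the upper bound. The lower bound is Assing's phenomenon, and we include the short proof. Since the surface has area $\asymp N$, an optimal $L^r$-bound yields the sup-norm exponent $1/r$ away from the cusps. Theorem A therefore has the strength of a twelfth moment, although only a sixth moment enters the proof.
\end{remark}

\begin{remark}
For even $\kappa$ we may keep only the $\asymp N$ forms with trivial character among the $\asymp N^{3/2}$ members of $\F_q$. It follows that almost all newforms on $\Gamma_0(p^{2n})$ satisfy $\|f\|_\infty\ll N^{1/6+\eps}$.
\end{remark}

The method also applies to the compact surfaces of \cite{HS}.

\medskip

\textbf{Theorem B.} (see Theorem \ref{t:compact}) \emph{Let $D$ be an indefinite quaternion division algebra over $\Q$, split at $p\ge5$. Let $f$ be a fixed Maass or holomorphic newform on $D^\times$ of level prime to $p$. For $\chi$ primitive modulo $q=p^n$, let $f_\chi$ be the twisted newform, of level $N\asymp q^2$. Then
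$$\sum_\chi\|f_\chi\|_\infty^6\ll q^{2+\eps}.$$
Hence $\|f_\chi\|_\infty\ll N^{1/6+\eps}$ for every $\chi$, and $\|f_\chi\|_\infty\ll N^{1/12+\eps}$ for almost all $\chi$.}

\medskip

Let us describe the argument, which uses no amplifier. All twists of $f$ can be realized as vectors in one automorphic representation. Their values are then correlations of a \emph{single} sequence with a three-parameter family of oscillating functions. A model is
$$F(a,b,c)=q^{-1/2}\sum_{m\le q}\lambda_f(m)\,e^{2\pi i(am+bm^2+cm^3)/q},$$
where $c$ stands for the twist and $(a,b)$ for the point of evaluation. On each residue class modulo $q^{1/3}$ the phase is quadratic. If each of these quadratic sums had square-root cancellation, the triangle inequality would give $F\ll q^{1/6}=N^{1/12}$. We can prove such cancellation on average. The difficulty is that for each $c$ the supremum selects the worst pair $(a,b)$, and all the quadratic sums that it selects might be exceptional. To exclude this for most $c$ is a problem of Kakeya type. It is solved, for an arbitrary sequence, by Theorem \ref{t:max}.

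Several tools in the proof come from restriction theory. The one quoted input is the decoupling theorem of Bourgain and Demeter \cite{BD}, in its $p$-adic form \cite{Li}. We use the broad--narrow dichotomy of Bourgain and Guth \cite{BG} and the high--low method of Guth, Solomon and Wang \cite{GSW}. Lemma \ref{l:kakeya} is a $p$-adic, variable-coefficient form of refined decoupling \cite{GIOW} for the cone, combined with the high--low method as in \cite{GGG}. It is a relative of Wu's estimate for regulus strips \cite{Wu}. On the arithmetic side, the stationary phase analysis of Whittaker functions follows \cite{Ass, HS, Fis}. What we add is the comparison of the phases of two different twists.

We do not improve the exponent $5/24$ for an arbitrary individual newform. We also do not know whether the exponent $1/12$ is sharp in Theorem B, where there is no Whittaker peak.

\section{Preliminaries}

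\subsection{Basic notations}

\subsubsection*{Generalities} Fix $p\ge5$, and let $q$ be a large power of $p$. Let $\psi$ be the component at $p$ of the standard character of $\Q\backslash\A$. For a power $R$ of $p$ put $e_R(x)=\psi(x/R)$. The symbol $\E$ denotes an average for the uniform probability measure, and variables range over $\Z_p$ unless stated otherwise. Norms $\|\cdot\|_r$ on compact spaces refer to probability measures. We put
$n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

\subsubsection*{Analytic functions} On $\C_p$ we normalize $|p|=1/p$. The ring $\Z_p\langle t\rangle$ of power series with coefficients tending to zero carries the Gauss norm $\|\cdot\|$. We use three standard facts about $F(z)=\sum a_iz^i$ over $\C_p$. The image of a disc is a disc. The number of zeros in $|z|\le d$ is the largest $i$ maximizing $|a_i|d^i$. If $F$ has no zeros in $|z|<d$, then $|F(z)/F(0)-1|\le|z|/d$ there.

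\subsubsection*{Asymptotic notation} Implied constants may depend on $p$, $\kappa$, $\eps$ and on any fixed form. The value of $\eps$ may vary between occurrences. We write $A\preceq B$ for $A\ll q^{O(\eps)}B$.

\subsection{A decoupling result}
Let $K$ be a power of $p$ and let $\gamma:\Z_p\to\C$ be locally constant. For $i$ modulo $K$ and $a,b\in\Z_p$ put
$$F_i(a,b)=\E_{r\equiv i\,(K)}\,\gamma(r)e_{K^2}(ar+br^2),\qquad F=\E_iF_i.$$

\begin{proposition}\label{p:dec}
There is a constant $C_K\ll K^\eps$, independent of $\gamma$, such that
\begin{equation}\label{e:dec}
\|F\|_6^6\le C_KK^{-3}\big(\E_i\|F_i\|_6^2\big)^3.
\end{equation}
Moreover, with the convention $0/0=0$,
\begin{equation}\label{e:wdec}
\frac{\|F\|_6^6}{(\E_r|\gamma(r)|)^2}\le C_KK^{-3}\,\E_i\frac{\|F_i\|_6^6}{(\E_{r\equiv i\,(K)}|\gamma(r)|)^2}.
\end{equation}
\end{proposition}

\begin{proof}
The first bound is $\ell^2L^6$ decoupling for the parabola over $\Q_p$ \cite[Theorem 1.1]{Li}, applied to the functions $F_i(K^2x_1,K^2x_2)$ on $K^{-2}\Z_p^2$, extended by zero. The second follows from H\"older's inequality in the form $(\E_i x_i)^3\le(\E_i\mu_i)^2\,\E_i(x_i^3/\mu_i^2)$.
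\end{proof}

\section{Local families}

We state here the two local results on which the paper rests.

\begin{definition}
A \emph{phase} is an element of $\Z_p\langle t\rangle$ with zero constant term. A family of phases is \emph{admissible} if the difference $\sum a_it^i$ of any two members satisfies
$$\max_{i\ge4}|a_i|\le p^{-1}\max_{i\le3}|a_i|.$$
A finite admissible family (repetitions allowed) is \emph{controlled by $H$ up to $q_0$} if, for every power $1\le R\le q_0$ of $p$, each residue class modulo $R$ contains at most $H/R$ members.
\end{definition}

For example, choose $a(c),b(c)$ arbitrarily for each $c$ modulo $q$. Then the phases $a(c)t+b(c)t^2+ct^3$ are controlled by $q$ up to $q$. Let $\QQ$ be the group of polynomials of degree at most $2$ over $\Z_p$ in a variable $s$, modulo constants. The following theorem is proved in Section \ref{s:max}.

\begin{theorem}\label{t:max}
Let $T$ be a power of $p$, let $\CC$ be controlled by $H$ up to $T^3$, and let $u:\Z_p\to\C$ be locally constant. Then
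$$\sum_{\Phi\in\CC}\big|\E_s\,u(s)e_{T^3}(\Phi(s))\big|^6\ll HT^\eps\ \E_t\,\E_{Q\in\QQ}\big|\E_{s\equiv t\,(T)}u(s)e_{T^3}(Q(s))\big|^6.$$
\end{theorem}

\begin{corollary}\label{c:max}
Let $q_0,T$ be powers of $p$ with $q_0\le T^3\ll q_0$, and let $\CC$ be controlled by $H$ up to $q_0$. For any finitely supported sequence $(c_s)_{s\in\Z}$,
$$\sum_{\Phi\in\CC}\Big|\sum_sc_se_{q_0}(\Phi(s))\Big|^6\ll HT^{6+\eps}\,\E_{0\le t<T}\,\E_{a,b}\Big|\sum_jc_{t+Tj}\,e_{T^2}(aj+Tbj^2)\Big|^6.$$
\end{corollary}

\begin{proof}
Multiply the phases by $T^3/q_0$, which changes $H$ by a bounded factor, and take $u(t)=T^3\sum_{s\equiv t\,(T^3)}c_s$.
\end{proof}

We turn to Whittaker functions. Let $E$ be a quadratic \'etale algebra over $\Q_p$ with maximal order $\OO_E$. Let $\Theta$ be a unitary character of $E^\times$ such that
$$\Theta(\exp z)=e_q(\Tr\theta z)\qquad(z\in p\OO_E)$$
for some $\theta\in\OO_E$. Let $\pi$ be the principal series or dihedral representation of $\GL_2(\Q_p)$ attached to $(E,\Theta)$ in \cite{JL}, realized in its $\psi$-Kirillov model. Its central character $\omega$ agrees with $\Theta$ on $1+p\Z_p$. Put $\PP(h)=\Nm(h-\theta)\in\Z_p[h]$.

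To each character $\chi$ of $(\Z/q\Z)^\times$ attach $k\in\Z_p$ with $\chi(\exp z)=e_q(kz)$ on $p\Z_p$. This fixes $k$ modulo $q/p$, and $p-1$ characters share each class. So we may, and do, choose the numbers $k$ distinct modulo $q$.

\begin{definition}
We call $\chi$ \emph{good} if $\PP(k)$ is a unit, or equivalently if $\pi\otimes\chi^{-1}$ has conductor $q^2$. For good $\chi$ define $v_\chi\in\pi$ by $v_\chi(m/q)=\chi(m)\mathbf 1_{\Z_p^\times}(m)$. For $x,y\in\Z_p$ with $y\ne0$ put
$$U(m)=|m|^{-1/2}\big(\pi(n(x)wn(y))v_\chi\big)(m/q).$$
Let $m_\pm=y(\PP'(k)\pm2\sqrt{\PP(k)})$. Suppose that $0\neq m\in\Z_p$ and that $m$ or $y$ is a unit. Then $m$ has \emph{type} $(P,S)$ if $|m|=1/P$ and $\min_\pm|m-m_\pm|=1/S^2$.
\end{definition}

Note that the larger of the two distances $|m-m_\pm|$ equals $1$. The vector $v_\chi$ is a translate of the newvector of $\pi\otimes\chi^{-1}$. It is an eigenvector for the diagonal subgroup of $\GL_2(\Z_p)$ and is fixed by the principal congruence subgroup of level $q$. Hence $U$ is supported on $\Z_p$. By the local functional equation, $\pi(w)v_\chi$ is a unimodular multiple of $v_{\omega\chi^{-1}}$, and $\omega\chi^{-1}$ is good. The next result is proved in Section \ref{s:phase}.

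\begin{proposition}\label{p:local}
If $p\mid y$, then $U$ is supported on $\Z_p^\times$. There is a constant $c>0$, depending only on $p$, for which the following hold.
\begin{enumerate}
\item If $|m|=1/P$, then $U(m)\ll(qP)^{1/6+\eps}$.
\item Let $S^3\le cq$ and $P\le cq^2$, and put $R=\max(1,S^2/P)$. The points of type $(P,S)$ form $O(1)$ discs $m_*+p^2PR\,\Z_p$. On each disc, $U(m_*+p^2PRs)$ is a sum of at most two terms
$$\eta\,S^{1/2}e_{q/R}(\Phi(s)),$$
where $\eta$ is a constant of modulus $1$ and $\Phi$ is a phase.
\item Fix $P,S,m_*$ as in (2). For each $\chi$ in a set of good characters, choose a pair $(x,y)$ for which $m_*$ has type $(P,S)$, and one of the resulting phases. These phases form a union of $p$ families, each controlled by $O(qP^3R^2S^{-3})$ up to $q/R$.
\item If $\PP(k)$ is a square and $y=1$, then $|U(m)|\gg q^{1/6}$ for some unit $m$.
\end{enumerate}
\end{proposition}

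\section{The main global result}

\subsection{The global family}
Normalize each $f\in\F_q$ by $\lambda_f(1)=1$, where $\lambda_f(m)\ll m^\eps$ are the Hecke eigenvalues. Its $L^2$-norm is then $q^{o(1)}$ by \cite{HL} and the Rankin--Selberg upper bound, so we may ignore it. The dimension formula gives $|\F_q|\asymp q^3$.

Let $\F'_q$ be the set of $f\in\F_q$ whose component $\pi$ at $p$ is not a twist of the Steinberg representation. For such $f$, the representation $\pi$ is of the kind considered above, with $\theta$ a unit. Indeed, supercuspidal representations are dihedral as $p$ is odd. In the principal series case, both inducing characters have conductor $q$, and they are unitary by Deligne's theorem.

The other members of $\F_q$ are twists of the finitely many newforms of level $p$. There are $O(q)$ of them. Expanding the twisting character in additive characters shows that each has sup-norm $\preceq q^{1/2}$.

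For $f\in\F'_q$ and $v\in\pi$, let $\phi_v$ be the automorphic form obtained from $f$ by replacing its newvector $\mathbf 1_{\Z_p^\times}$ at $p$ with $v$. For good $\chi$, let $f_\chi\in\F'_q$ be the twist of $f$ with component $\pi\otimes\chi^{-1}$. It has the same sup-norm as $\phi_{v_\chi}$. Every $f$ has $\asymp q$ good characters, so every member of $\F'_q$ equals $f_\chi$ for $\asymp q$ pairs $(f,\chi)$.

\subsection{Statement of the main theorem}

\begin{theorem}\label{t:main}
We have $\sum_{f\in\F_q}\|f\|_\infty^6\ll q^{4+\eps}$. Moreover, $\|f\|_\infty\gg q^{1/6-\eps}$ for $\gg q^3$ forms $f\in\F_q$.
\end{theorem}

Theorem A follows at once. The arithmetic input is the following sixth moment.

\begin{proposition}\label{p:sixth}
Let $T\ll q^{1/3}$ be a power of $p$ and let $1\le\nu\preceq T^2$. Let $(m_j)_{0\le j<\nu}$ be an arithmetic progression of positive integers $\preceq q$ prime to $p$, whose common difference is a power of $p$. If $|\beta_j|\le1$, then
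$$\sum_{f\in\F_q}\E_{a,b}\Big|\sum_{j<\nu}\beta_j\lambda_f(m_j)e_{T^2}(aj+Tbj^2)\Big|^6\preceq q^3\nu^3.$$
\end{proposition}

\subsection{The proof of Theorem \ref{t:main}}
We assume Proposition \ref{p:sixth} for now.

\subsubsection*{The lower bound}
A Whittaker coefficient is bounded by the sup-norm. So Proposition \ref{p:local}(4) gives $\|f_\chi\|_\infty\gg q^{1/6-\eps}$ whenever $\PP(k)$ is a non-zero square modulo $p$. A monic quadratic takes such a value on at least $(p-3)/2\ge1$ classes modulo $p$. This gives $\gg q^4$ pairs $(f,\chi)$, hence $\gg q^3$ forms.

\subsubsection*{Reduction of the upper bound}
The forms outside $\F'_q$ contribute $\preceq q\cdot q^3$. For the others, strong approximation shows that the sup-norm of $\phi_{v_\chi}$ is attained with archimedean component $z$ in the fundamental domain of $\mathrm{SL}_2(\Z)$ and with $p$-component in $\GL_2(\Z_p)$. Modulo the diagonal subgroup, the latter is $n(x)wn(y)$ or $n(x)wn(y)w$ with $x,y\in\Z_p$. The second case reduces to the first with $\omega\chi^{-1}$ in place of $\chi$. By local constancy we may take $y\neq0$.

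Put $M=q/\Im z$, and let $m'$ be the prime-to-$p$ part of $m$. At such a point the Whittaker expansion reads
\begin{equation}\label{e:whit}
\phi(z)=M^{-1/2}\sum_{m\ge1}\beta(m)\lambda_f(m')U(m),\qquad\beta(m)=(m/M)^{(\kappa-1)/2}e^{2\pi imz/q}.
\end{equation}
If $M\le1$, this is $\preceq q^{1/6}$ by Proposition \ref{p:local}(1). The rest of the fundamental domain is covered by $O(\log q)$ hyperbolic discs of radius $1$. As $\Im(z)^{-\kappa/2}\phi(z)$ is holomorphic, the supremum of $|\phi|^6$ on such a disc is bounded by a constant times its integral over the concentric disc of radius $2$. It therefore suffices to show, for each $z$ with $1\ll M\ll q$, that
\begin{equation}\label{e:goal}
\sum_{f\in\F'_q}\ \sum_{\chi\text{ good}}\ \sup_{x,y}|\phi(z)|^6\preceq q^5.
\end{equation}
Any part of \eqref{e:whit} that is uniformly $\preceq q^{1/6}$ may be discarded. In particular we may assume $m\le X=Mq^\eps$.

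\subsubsection*{The transition range}
The integers $m\le X$ with given $P$ and with $S^3>cq$ number $O(1+X/\max(P,q^{2/3}))$. Since $P\le X$, Proposition \ref{p:local}(1) bounds their contribution to \eqref{e:whit} by
$$\preceq M^{-1/2}(qP)^{1/6}+q^{1/6}M^{1/2}\max(P,q^{2/3})^{-5/6}\preceq q^{1/6}.$$

\subsubsection*{The oscillatory range}
There remain $O(\log^2q)$ types $(P,S)$, and we fix one. Let $R$ be as in Proposition \ref{p:local}(2), let $T$ be the least power of $p$ with $T^3\ge q/R$, and put $L=X/(PR)$. If $L\le T$, then this type contributes
$$\preceq M^{-1/2}S^{1/2}(1+L)\preceq S^{1/2}+L^{1/2}\ll q^{1/6},$$
because $S\le PR$. So assume $L>T$.

For given $f,\chi,x,y$, only $O(1)$ discs occur in Proposition \ref{p:local}(2). They lie among the $O(R)$ discs $m_*+p^2PR\,\Z_p$ with $|m_*|=1/P$. Hence we may bound the contribution of each of these discs to \eqref{e:goal} separately and add the results.

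Fix a disc, with $m_*$ an integer. For each $f$ and $\chi$ select the worst pair $(x,y)$ and the worst phase. By Proposition \ref{p:local}(3), Corollary \ref{c:max} applies for each $f$, with $H\ll qP^3R^2S^{-3}$ and
$$c_s=\beta(m)\lambda_f(m_*/P+p^2Rs)\,\mathbf 1_{1\le m\le X},\qquad m=m_*+p^2PRs.$$
The right side of the corollary no longer involves the phases. Its inner sums run over progressions of length $O(L/T)$, and $L/T\preceq T^2$. By Proposition \ref{p:sixth}, the disc contributes
$$\preceq M^{-3}S^3\cdot qP^3R^2S^{-3}\cdot T^6\cdot q^3(L/T)^3\preceq q^5R^{-2}.$$
Summing over the $O(R)$ discs gives \eqref{e:goal}.\qed

\subsection{The proof of Proposition \ref{p:sixth}}
We need a large sieve inequality in the spirit of \cite{DI}. For families with varying character, a pure $\ell^2$-bound of the expected strength can fail \cite{IL}. An additional $\ell^1$-term is harmless here.

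\begin{lemma}\label{l:sieve}
Let $X\preceq q$, and let $a(\mathbf m)$ be supported on triples of positive integers $m_1,m_2,m_3\le X$ prime to $p$. Then
$$\sum_{f\in\F_q}\Big|\sum_{\mathbf m}a(\mathbf m)\prod_{i=1}^3\lambda_f(m_i)\Big|^2\preceq q^3\Big(\sum_{\mathbf m}|a(\mathbf m)|^2\gcd(m_1,m_2)+\frac1q\Big(\sum_{\mathbf m}|a(\mathbf m)|\Big)^2\Big).$$
\end{lemma}

\begin{proof}
In this proof, norms refer to counting measure and $\omega$ is the Dirichlet character of $f$. By the Hecke relations the inner sum is $\sum_{d,r}\omega(d)b_d(r)\lambda_f(r)$, with $b_d(r)$ independent of $f$. Here $rd^2=m_1m_2m_3$ and $d=d_1d_2$ with $d_1\mid\gcd(m_1,m_2)$ and $d_2\mid m_3$. The divisor bound gives
\begin{equation}\label{e:b}
\sum_d(1+d/q)\|b_d\|_2^2\preceq\sum_{\mathbf m}|a(\mathbf m)|^2\gcd(m_1,m_2),\qquad\sum_d\|b_d\|_1\preceq\|a\|_1.
\end{equation}
For each $\omega$ modulo $q$ with $\omega(-1)=(-1)^\kappa$, extend the newforms to an orthogonal basis of level $q^2$ and apply the Petersson formula \cite[Chapter 14]{IK}. Then sum over $\omega$. The left side of the lemma is $\preceq q^3(\Sigma_1+\Sigma_2)$, where
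$$\Sigma_1=\sum_r\sum_{d\equiv\pm d'\,(q)}|b_d(r)b_{d'}(r)|,$$
$$\Sigma_2=\sum_{d,d'}\sum_{q^2\mid c}\frac1c\max_{x_0}\Big|\sideset{}{^*}\sum_{\substack{x\bmod c\\x\equiv x_0\,(q)}}\sum_{r,r'}b_d(r)\overline{b_{d'}(r')}\,e^{2\pi i(rx+r'\bar x)/c}J_{\kappa-1}\Big(\frac{4\pi\sqrt{rr'}}c\Big)\Big|.$$
By Cauchy--Schwarz in each class modulo $q$, the sum $\Sigma_1$ is $\preceq$ the first sum in \eqref{e:b}. By Weil's bound for Kloosterman sums with character \cite[Theorem 9.2]{KL}, the terms of $\Sigma_2$ with $c>q^{20}$ contribute $\preceq\|a\|_1^2/q$.

Let $c=q^2c_0\le q^{20}$. For $0<\sigma<1$, Mellin inversion gives $J_{\kappa-1}(t)=\int t^{\sigma+i\tau}\mu_\sigma(\tau)\,d\tau$ with $\mu_\sigma(\tau)\ll(1+|\tau|)^{-1-\sigma}$. We use this with $\sigma=\eps$ or $1-\eps$ to separate $r$ from $r'$, noting that $\sqrt{rr'}\preceq q^3/(dd')$. Then we apply Cauchy--Schwarz in $x$ and orthogonality. The term indexed by $(d,d',c)$ is
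$$\preceq\frac1q\min\Big(1,\frac q{dd'c_0}\Big)\big(E_d(c_0)E_{d'}(c_0)\big)^{1/2},\qquad E_d(c_0)=\sum_{r\equiv r'\,(qc_0)}|b_d(r)b_d(r')|.$$
Separating the terms $r=r'$ and using the divisor bound for $r-r'$, we get
$$\sum_{c_0\le q^{18}}\min\Big(1,\frac q{dc_0}\Big)E_d(c_0)\preceq\frac qd\|b_d\|_2^2+\|b_d\|_1^2.$$
By Cauchy--Schwarz in $c_0$, the remaining part of $\Sigma_2$ is
$$\preceq\Big(\sum_dd^{-1/2}\|b_d\|_2+q^{-1/2}\sum_d\|b_d\|_1\Big)^2\preceq\sum_d\|b_d\|_2^2+\frac1q\Big(\sum_d\|b_d\|_1\Big)^2.$$
Now apply \eqref{e:b}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sixth}]
Call the inner sum $\Sigma$, and expand $\Sigma^3$ over triples $(j_1,j_2,j_3)$. The terms with $j_1=j_2$ total $\preceq\nu|\Sigma|$. They are acceptable because $\E_a|\Sigma|^2\preceq\nu$.

Group the other triples by the values of $\sum j_i$ modulo $T^2$ and $\sum j_i^2$ modulo $T$. Apply Parseval's identity in $(a,b)$, and then Lemma \ref{l:sieve} to each group. The result is
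$$\preceq q^3\Big(\nu\sum_{j_1\ne j_2}\gcd(m_{j_1},m_{j_2})+\frac{J_6}q\Big),\qquad J_r=\E_{a,b}\Big|\sum_{j<\nu}e_{T^2}(aj+Tbj^2)\Big|^r.$$
Since $\gcd(m_{j_1},m_{j_2})=\gcd(m_{j_1},j_1-j_2)$, the first term in parentheses is $\preceq\nu^3$. The quantity $J_4$ counts solutions of $j_1+j_2\equiv j_3+j_4\pmod{T^2}$ with $T\mid(j_1-j_3)(j_1-j_4)$. Hence $J_4\preceq\nu^2+\nu^3/T$, and
$$J_6\le\nu^2J_4\preceq\nu^3(\nu+\nu^2/T)\preceq\nu^3T^3\ll\nu^3q.\qedhere$$
\end{proof}

\section{The maximal inequality}\label{s:max}

This section proves Theorem \ref{t:max} and involves no automorphic forms.

\subsection{Reduction to a bilinear statement}
On $\Z_p\times\QQ$ define
$$g(t,Q)=\big|\E_{s\equiv t\,(T)}u(s)e_{T^3}(Q(s))\big|^2.$$
The bound to be proved is $HT^\eps\|g\|_3^3$. For $I\subseteq\Z_p$ put $F_I(\Phi)=\int_Iu(s)e_{T^3}(\Phi(s))\,ds$, and write $F=F_{\Z_p}$.

\begin{proposition}\label{p:broad}
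Suppose that $\|g\|_3=1$. Let $I_1,I_2$ be distinct classes modulo $p$, and let $v\ge1$. Then $O(HT^\eps v^{-6})$ members of $\CC$ satisfy $\min_i|F_{I_i}(\Phi)|\ge v$.
\end{proposition}

\begin{proof}[Proof that Proposition \ref{p:broad} implies Theorem \ref{t:max}]
Let $C(T)$ be the best constant in $\sum_\CC|F|^6\le C(T)H\|g\|_3^3$. Clearly $C(1)\le1$. Normalize $\|g\|_3=1$. The function $g$ is constant on each of $T^4$ sets of equal measure (the $T$-cells defined below), so $g\le T^{4/3}$ and $|F_I|\le T^{2/3}$.

For each $\Phi$, either two classes $I$ modulo $p$ have $|F_I|\ge|F|/3p$, or one has $|F_I|\ge2|F|/3$. By the proposition and a dyadic decomposition, the members of the first kind contribute $O(HT^\eps)$.

For the second kind, let $I=t_0+p\Z_p$ and write
$$\Phi(t_0+ps)=\Phi(t_0)+\alpha ps+\beta p^2s^2+p^3\tilde\Phi(s),\qquad0\le\alpha<p^2,\quad0\le\beta<p,$$
with $\tilde\Phi$ a phase. Suppose that two members share $(\alpha,\beta)$ and that their difference has Taylor coefficients $a_i$ at $t_0$. Then the difference of the new phases has coefficients $p^{i-3}a_i$. So for fixed $(t_0,\alpha,\beta)$ the new family is admissible and its distances have not decreased. It is therefore controlled by $H$.

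Apply the definition of $C(T/p)$ to this family and to $u(t_0+ps)e_{T^3}(\alpha ps+\beta p^2s^2)$. The resulting values of $\|g\|_3^3$ average to $1$ over the $p^4$ triples $(t_0,\alpha,\beta)$, and the change of variable gives a factor $p^{-6}$. Thus
$$C(T)\le(3/2)^6p^{-2}\,C(T/p)+O(T^\eps)\le\tfrac12C(T/p)+O(T^\eps),$$
and $C(T)\ll T^\eps$.
\end{proof}

\subsection{Cells}
Fix a power $K$ of $p$, depending on $\eps$, with $\max(4,C_K)\le K^\eps$.

Write a member of $\CC$ as $at+bt^2+ct^3+t^4r(t)$. Admissibility says that $r$ is a Lipschitz function of $(a,b,c)$ with constant $1/p$. Extend this function to $\Z_p^3$ by using the nearest point at which it is defined, breaking ties by a fixed ordering. In an ultrametric space this preserves the Lipschitz constant. So $\CC$ lies in an admissible family $\mathcal X$ isometric to $\Z_p^3$, which we equip with Haar measure.

For each $t$, the map $\Phi\mapsto(\Phi'(t),\Phi''(t),\Phi'''(t))$ is an isometry from $\mathcal X$ to $\Z_p^3$, hence a measure-preserving bijection. Let $Q_{\Phi,t}\in\QQ$ be the second-order Taylor polynomial of $\Phi$ at $t$. For $h$ on $\Z_p\times\QQ$ put
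$$\RR h(\Phi)=\E_t\,h(t,Q_{\Phi,t}).$$

For $\ell\mid T$ let $\QQ_{t,\ell}=\{Q:\ell^2\mid Q'(t),\ \ell\mid Q''\}$. This group depends only on $t$ modulo $\ell$. The \emph{$\ell$-cells} are the $\ell^4$ sets $(t+\ell\Z_p)\times(Q+\QQ_{t,\ell})$. As $t$ runs over a class modulo $\ell$, the point $(t,Q_{\Phi,t})$ stays in one $\ell$-cell, and that cell depends only on $\Phi$ modulo $\ell^2$. Let $g_\ell$ be the average of $g$ over $\ell$-cells, so that $g_T=g$. Finally put
$$V_\ell h(t,Q)=\E_a\,h(t,Q+\ell^2as).$$
This operator commutes with averaging over cells of any size.

\begin{lemma}\label{l:cells}
\begin{enumerate}
\item If $\ell\mid\ell'\mid T$ and $A>0$, then
$$\RR V_\ell\min(A,g_{\ell'})\le\RR\min(A,V_\ell g_{\ell'})\le\RR\min(A,g_\ell).$$
\item If $K\mid\ell\mid T$, then
$$\|g_\ell-V_{\ell/K}g_\ell\|_3^3\ll\frac\ell{\min(T,\ell^2)}\|g\|_3^3.$$
\end{enumerate}
\end{lemma}

\begin{proof}
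Put $R=\min(T,\ell^2)$. Open the square defining $g$ as an average over $s,s'\equiv t\pmod T$. The operator $V_\ell$ imposes the condition $T^3\mid\ell^2(s-s')$. Now $(s-t)^2-(s'-t)^2$ is divisible by $T(s-s')$. So $V_\ell g(t,\cdot)$ is invariant under the group
$$\Gamma_t=(\ell^2/R)(s-t)^2\,\Z_p.$$
As $\ell^2/R$ divides $\ell$, it is invariant under $\QQ_{t,\ell}$. Thus on each $\ell$-cell, $V_\ell g$ is a function of $t$ alone, with mean $g_\ell$. The same is then true of $V_\ell g_{\ell'}$. Part (1) follows from the concavity of $\min(A,\cdot)$.

We also obtain
$$(g_\ell-V_{\ell/K}g_\ell)(t,\cdot)=\E_{t'\equiv t\,(\ell)}\,\Pi_{t'}g(t',\cdot),$$
where $\Pi_{t'}$ is $V_\ell-V_{\ell/K}$ followed by averaging over $\Gamma_{t'}$. This is an orthogonal projection of $L^2(\QQ)$ onto a span of characters, and its norm on $L^\infty$ is at most $2$. A character in the ranges of both $\Pi_{t'}$ and $\Pi_{t''}$ is trivial on $(\ell^2/R)(t'-t'')s\Z_p$ and non-trivial on $(\ell/K)^2s\Z_p$. This forces $|t'-t''|<K^2/R$.

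So each character occurs for a proportion at most $K^2\ell/R$ of the $t'\equiv t\pmod\ell$. The operator $h\mapsto\E_{t'}\Pi_{t'}h(t',\cdot)$ therefore has norm at most $(K^2\ell/R)^{1/2}$ on $L^2$ and at most $2$ on $L^\infty$. The Riesz--Thorin theorem gives (2).
\end{proof}

\subsection{A Kakeya estimate}

\begin{lemma}\label{l:kakeya}
Let $\ell\ge K^8$ and $m>0$, and let $h\ge0$ be constant on $\ell$-cells. The set of $\Phi\in\mathcal X$ with
$$\RR h(\Phi)\ge m,\qquad\RR V_{\ell/K^i}h(\Phi)\le\tfrac12\RR h(\Phi)\quad(i=1,2)$$
consists of $O(\ell^{3+\eps}m^{-4}\|h\|_4^4)$ classes modulo $\ell^2$.
\end{lemma}

\begin{proof}
Decompose $h$ under the action of $a\in\Z/K^4\Z$ by $Q\mapsto Q+(\ell^2/K^4)as$. The function $h-V_{\ell/K}h$ is a sum of at most $K^4$ components $h^*$, whose characters have order greater than $K^2$. Each is constant on $\ell$-cells, satisfies $|h^*|\le V_{\ell/K^2}h$, and obeys
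\begin{equation}\label{e:char}
h^*(t,Q+\delta as)=e_{K^2}(a)h^*(t,Q)\qquad(a\in\Z_p)
\end{equation}
for some multiple $\delta$ of $\ell^2/K^4$. For a power $R$ of $p$ define
$$\BB(R)=\E_{\Phi\in\mathcal X}\,\E_{t_0}\frac{|\E_{t\equiv t_0\,(R)}h^*(t,Q_{\Phi,t})|^6}{(\E_{t\equiv t_0\,(R)}|h^*(t,Q_{\Phi,t})|)^2}.$$
At each $\Phi$ in our set, some component has $|\RR h^*|\gg\RR h$ and $\RR|h^*|\le\RR h$, so $|\RR h^*|^6/(\RR|h^*|)^2\gg m^4$. There are $\ell^6$ classes modulo $\ell^2$. It therefore suffices to prove that $\BB(1)\ll\ell^{-3+\eps}\|h\|_4^4$.

H\"older's inequality gives $\BB(1)\le\BB(K^2)$. It also gives $\BB(R)\le\|h^*\|_4^4\le\|h\|_4^4$ for every $R$, because $Q_{\Phi,t}$ is uniformly distributed in $\QQ$. The required bound follows by iteration once we show that
\begin{equation}\label{e:step}
\BB(R)\le C_KK^{-3}\BB(KR)\qquad\text{for }K^2\le R\le\ell/K^4.
\end{equation}

Fix $t_0$. For $a,b\in\Z_p$, let $\Phi^{a,b}\in\mathcal X$ be the phase whose first three derivatives at $t_0$ exceed those of $\Phi$ by $0$, $\delta a/R$ and $2\delta b/R^2$. These increments lie in $\Z_p$. The map $\Phi\mapsto\Phi^{a,b}$ preserves measure, and $\Psi=\Phi^{a,b}-\Phi$ is divisible by $\delta/R^2$. At $t=t_0+Rr$ we therefore have
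$$\Psi'(t)\equiv\delta(ar+br^2)\pmod{\delta R},\qquad\Psi''(t)\equiv0\pmod{\delta/R}.$$
Since $K^2\mid R$ and $\ell\mid\delta/R$, equation \eqref{e:char} gives
$$h^*(t,Q_{\Phi^{a,b},t})=e_{K^2}(ar+br^2)\,h^*(t,Q_{\Phi,t}).$$
Replace $\Phi$ by $\Phi^{a,b}$ in the definition of $\BB(R)$ and average over $a,b$. Apply \eqref{e:wdec} with $\gamma(r)=h^*(t,Q_{\Phi,t})$, and then undo the replacement. This gives \eqref{e:step}.
\end{proof}

\subsection{The proof of Proposition \ref{p:broad}}

\subsubsection*{Choice of a level and a scale}
Put $c_\Phi(t)=\E_{s\equiv t\,(T)}u(s)e_{T^3}(\Phi(s))$. Then $F_I(\Phi)=\int_Ic_\Phi$ (we may assume $T\ge p$), and $|c_\Phi(t)|^2=g(t,Q_{\Phi,t})$. Let $\Phi$ be one of the members to be counted. Discard the $t$ with $|c_\Phi(t)|\le v/2$ and decompose dyadically. We find powers $A_1,A_2$ of $2$ in $[v^2/4,2T^{4/3}]$ with
\begin{equation}\label{e:level}
\Big|\int_{I_i}c_\Phi(t)\,\mathbf 1_{A_i/2<|c_\Phi(t)|^2\le A_i}\,dt\Big|\gg vT^{-\eps}\qquad(i=1,2).
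\end{equation}
Put $A=\max(A_1,A_2)$ and $m_\ell=\RR\min(A,g_\ell)(\Phi)$. By \eqref{e:level}, $m_T\gg vA^{1/2}T^{-\eps}$.

Among the scales $\ell=T/K^j\ge1$, choose one that maximizes $4^jm_\ell$. Let $m$ be the power of $2$ with $m\le m_\ell<2m$. As $4^j\le T^\eps$, we have
\begin{equation}\label{e:m}
m\gg vA^{1/2}T^{-\eps}\gg v^2T^{-\eps}.
\end{equation}
There are $O(T^\eps)$ choices of $(A_1,A_2,\ell,m)$, so we may count only the $\Phi$ with one fixed choice.

If $\ell<K^8$, then $m\le\sup g_\ell\le\ell^4\ll1$. So $v\ll T^\eps$, and the bound $|\CC|\le H$ suffices. Assume from now on that $\ell\ge K^8$. Maximality gives $m_{\ell/K^i}\le m_\ell/4$ for $i=1,2$.

\subsubsection*{The number of classes}
Let $h=\min(A,\max(0,g_\ell-V_{\ell/K}g_\ell))$. Then
$$h\le\min(A,g_\ell)\le h+\min(A,V_{\ell/K}g_\ell).$$
Lemma \ref{l:cells}(1) gives $\RR h(\Phi)\ge3m_\ell/4$ and $\RR V_{\ell/K^i}h(\Phi)\le m_\ell/4$. Also $\|h\|_4^4\le A\|g_\ell-V_{\ell/K}g_\ell\|_3^3$. By Lemmas \ref{l:kakeya} and \ref{l:cells}(2), our phases lie in
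\begin{equation}\label{e:classes}
\ll T^\eps\frac{A\ell^4}{m^4\min(T,\ell^2)}
\end{equation}
classes modulo $\ell^2$.

If $\ell^2\le T$, we use that each class contains at most $H/\ell^2$ members of $\CC$. The total is $\ll HT^\eps Am^{-4}$, which is $\ll HT^\eps v^{-6}$ by \eqref{e:m}.

\subsubsection*{The number of phases in a class}
Suppose that $\ell^2>T$. Fix one of our phases $\Phi_0$ and consider those $\Phi\equiv\Phi_0\pmod{\ell^2}$. The functions
$$\eta_{x,j}(s)=\mathbf 1_{s\equiv x\,(T)}\,e_{T^3}(-\Phi_0(s)-\ell^2js),\qquad0\le x<T,\quad0\le j<T^2/\ell^2,$$
are orthogonal. Since $T^3\mid\ell^2T^2$, the restriction of $e_{T^3}(-\Phi)$ to each class modulo $T$ is a multiple of one of them.

Let $u_i$ be the projection of $u$ onto the span of those $\eta_{x,j}$ with $x\in I_i$ and $A_i/2<g(x,Q_{\Phi_0,x}+\ell^2js)\le A_i$. Then the integral in \eqref{e:level} equals $\E_s\,u_i(s)e_{T^3}(\Phi(s))$, and $u_i$ does not depend on $\Phi$. By Lemma \ref{l:cells}(1),
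$$\|u_i\|_2^2\le\frac{T^2}{\ell^2}\,\RR V_\ell\min(A,g)(\Phi_0)\le\frac{2mT^2}{\ell^2}.$$

We bound the Gram matrix of the functions $e_{T^3}(\Phi(s_1)+\Phi(s_2))$ on $I_1\times I_2$. For two members put $B=\max(1,T^3\|\Phi_1-\Phi_2\|)$. If $B\ge p^2$, their inner product is $\prod_i\int_{I_i}e_B(\Psi)$ for a phase $\Psi$ of norm $1$. By admissibility, $\Psi'$ reduces modulo $p$ to a non-zero polynomial of degree at most $2$. The product vanishes unless both $I_1$ and $I_2$ are roots of it. In that case both roots are simple, and each integral is $O(B^{-1/2})$. So the inner product is always $O(1/B)$.

For given $\Phi_1$ and $B$ there are at most $HB/T^3$ choices of $\Phi_2$. Schur's test gives
$$\sum_{\Phi\in\CC}\prod_{i=1}^2\big|\E_s\,u_i(s)e_{T^3}(\Phi(s))\big|^2\ll HT^{-3+\eps}\|u_1\|_2^2\|u_2\|_2^2.$$
By \eqref{e:level}, the class contains $O(HT^{1+\eps}\ell^{-4}m^2v^{-4})$ of our phases. Multiplying by \eqref{e:classes} gives $O(HT^\eps Am^{-2}v^{-4})$ in all, which is $O(HT^\eps v^{-6})$ by \eqref{e:m}.\qed

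\section{The $p$-adic stationary phase analysis}\label{s:phase}

We now prove Proposition \ref{p:local}.

\subsection{An integral formula}
The gamma factors of the twists of $\pi$ are those of the twists of $\Theta$, up to a fixed constant $\lambda$ of modulus $1$. The local functional equation \cite{JL} and Mellin inversion therefore give, for $v\in C_c^\infty(\Q_p^\times)$,
$$(\pi(w)v)(r)=\lambda\,\omega(r)\int_E\Theta^{-1}(\xi)|\Nm\xi|^{-1/2}\psi(\Tr\xi)\,v(\Nm\xi/r)\,d\xi;$$
compare \cite[Section 3]{Ass}. The measure is self-dual. In the split case the integral is summed over cosets of $\OO_E^\times$. Writing $t=\Nm\xi/m$, we obtain
\begin{equation}\label{e:int}
U(m)=\eta_0\,q\,\omega(m)e_q(xm)\int_{|t|=1}\Theta^{-1}(\xi)\chi(t)e_q(\Tr\xi+yt)\frac{d\xi}{|\Nm\xi|},\qquad|\eta_0|=1.
\end{equation}

Cut the domain into cosets $\xi=\xi_0\exp\zeta$ with $\zeta\in p^3\OO_E$. On each, the integrand is a constant times $e_q(\varphi(\zeta))$, where $\varphi=\Tr((k-\theta)\zeta+\xi)+yt$. Put $h=k+yt$. Then
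$$d\varphi=\Tr(G\,d\zeta),\qquad G=\xi-\theta+h.$$
A coset contributes only if $G\in p\OO_E$ on it. In particular $\xi$ is integral, so $O(1+\log P)$ cosets contribute. If $p\mid y$, then $\xi\equiv\theta-k$ is a unit, and so is $m$. This proves the assertion on the support.

The equation $G=0$ is equivalent to
\begin{equation}\label{e:crit}
\xi=\theta-h,\qquad\PP(k+yt)=mt.
\end{equation}
So over $\C_p$ there are at most two critical points, counted with multiplicity. At a critical point put $\sigma=y\PP'(h)-m$. Then $\sigma^2=(m-m_+)(m-m_-)$ is the discriminant of the quadratic in \eqref{e:crit}, and $|\sigma|=1/S$.

Let $\xi_1,\xi_2$ be the coordinates of $\xi$ in $E\otimes\C_p=\C_p^2$. In these coordinates the Hessian of $\varphi$ is
$$\begin{pmatrix}\xi_1+yt&yt\\yt&\xi_2+yt\end{pmatrix}.$$
On a contributing coset it has a unit entry. At a critical point its determinant is $-t\sigma$.

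\subsection{Proof of part (1)}
Choose coordinates $\zeta_1,\zeta_2$ on $\OO_E\cong\Z_p^2$ in which $\partial_1^2\varphi(0)$ is a largest entry of the Hessian. Its absolute value is at least $1/p$, and the entries vary by at most $p^{-2}$ on the polydisc $|\zeta_i|\le p^{-2}$ over $\C_p$. If $\partial_1\varphi$ has no zero on the coset, the coset contributes nothing. Otherwise $\partial_1\varphi=0$ defines an analytic graph over the disc $|\zeta_2|\le p^{-2}$. Let $\varphi_1(\zeta_2)$ be the restriction of $\varphi$ to this graph. The $\zeta_1$-integral is a Gauss sum, equal to $e_q(\varphi_1(\zeta_2))$ times a constant of size $\asymp q^{-1/2}$.

The function $\varphi_1'$ has at most two zeros $z_i$ in the disc. If $\mu$ is its supremum there, then
\begin{equation}\label{e:weier}
|\varphi_1'(\zeta_2)|\asymp\mu\prod_i|\zeta_2-z_i|.
\end{equation}

We claim that $\mu\gg P^{-1/2}$. On the graph, $G=O(\mu)$. If $p\mid y$, then $\xi$ is a unit and varies more than $yt$ does, so $\mu\gg1$. Now let $y$ be a unit. Put $\rho=\max_i|\xi_i|\ge P^{-1/2}$, and suppose that $\mu=\tau^2\rho$ with $\tau\le1$. On the graph,
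$$\PP(h)-mt=\Nm(\xi-G)-\Nm\xi=O(\tau^2\rho^2).$$
The left side is a quadratic in $t$ with unit leading coefficient. So the values of $t$ form a disc of radius $O(\tau\rho)$, and $\xi=G+\theta-h$ varies by $O(\tau\rho)$. Thus the larger of $\xi_1,\xi_2$, and their product $mt$, vary by factors $1+O(\tau)$. Hence $\zeta$ varies by $O(\tau)$. This forces $\tau\gg1$ and proves the claim.

Let $d$ be the distance from $\zeta_2$ to the nearest zero, with $d=p^{-2}$ if there is none. On a ball of radius $\asymp d$ about $\zeta_2$, the map $\varphi_1$ multiplies distances by $|\varphi_1'(\zeta_2)|$. The integral over this ball vanishes once $qd|\varphi_1'(\zeta_2)|$ exceeds a constant. By \eqref{e:weier}, only points with $d\ll(q\mu)^{-1/3}$ remain. So the coset contributes $O(q^{1/2}(q\mu)^{-1/3})=O((qP)^{1/6})$ to $U(m)$. This proves (1).

\subsection{Proof of part (2)}
The type is constant on the open disc $|m-m_*|<1/(PR)$, which avoids $0$ and $m_\pm$. Every point of type $(P,S)$ lies at distance $1/(PR)$ from one of $0,m_+,m_-$. This gives the $O(1)$ discs.

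Let $c$ be small. If $\varphi_1'$ has no zero, the coset contributes nothing, since $q\mu\gg c^{-1/2}$. At a zero we have $|\varphi_1''|\asymp1/S$. By \eqref{e:weier}, the zeros are then $\gg1/S$ apart, and $|\varphi_1'|\gg d/S$. So only points with $d\ll(S/q)^{1/2}\le c^{1/2}/S$ contribute. A zero that close to $\Q_p$ lies in $\Q_p$, and on such a ball the quadratic term of $\varphi_1$ dominates. Evaluating the Gauss sums gives
\begin{equation}\label{e:exact}
U(m)=\eta_0S^{1/2}\sum_t\gamma\,\omega(m)e_q(xm)\Theta^{-1}(\xi)\chi(t)e_q(\Tr\xi+yt).
\end{equation}
The sum is over the solutions of \eqref{e:crit} with $t\in\Z_p^\times$, and $\gamma$ is the Weil index of the Hessian.

Put $m=m_*+p^2PRs$. On $|s|<p^2$ the functions $\sigma,t,\xi_1,\xi_2$ continue analytically. They have no zeros there, because $\PP(k)\neq0$ and $\xi_1\xi_2=mt$. Hence for $|s|\le1$ they and $m$ vary by factors within $p^{-2}$ of $1$. So the same branches occur in \eqref{e:exact} for all $s\in\Z_p$. Moreover $\gamma$ is constant on each branch, since $\partial_1^2\varphi$ and the Hessian determinant keep their square classes.

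Each term of \eqref{e:exact} is therefore a constant times $e_q(\Psi(m))$ with $\Psi$ analytic. As $\xi$ is a critical point, we may differentiate in $m$ with $\xi$ held fixed. This gives
\begin{equation}\label{e:mom}
\Psi'(m)=x+\frac{\Tr\theta-h}m.
\end{equation}
Put $\Phi(s)=(\Psi(m)-\Psi(m_*))/R$. Then $\Phi'(s)=p^2P\,\Psi'(m)$ is bounded by $p^{-2}$ on $|s|<p^2$. So $\Phi$ is a phase, which proves (2).

\subsection{Proof of part (3)}
Sort the members by the class of $x$ modulo $p$. Take two members of one class, with parameters $(k_i,x_i,y_i)$ and functions $t_i,h_i,\sigma_i$. Put $x=x_1-x_2\in p\Z_p$ and $\Delta=\Psi_1'-\Psi_2'$. By \eqref{e:mom},
$$\tilde h:=h_1+m\Delta=h_2+xm.$$
We expand $Z=\tilde h-k_1-y_1\PP(\tilde h)/m$ about $h_1$ and about $h_2$, using $\PP(h_i)=mt_i$. The two results are
\begin{align}
Z&=-\Delta\,(\sigma_1+y_1m\Delta),\label{e:Z1}\\
Z&=k_2-k_1+(y_2-y_1)t_2+x(1-y_1x)m-y_1x\PP'(h_2).\label{e:Z2}
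\end{align}
Substitute $m=\PP(k_2)/t_2+y_2\PP'(k_2)+y_2^2t_2$ in \eqref{e:Z2}. Then $t_2Z$ becomes a polynomial in $t_2$ of degree at most $2$. Its constant term is $x$ times a unit, and its linear coefficient is congruent to $k_2-k_1$ modulo $x$. So its Gauss norm is at least $|k_1-k_2|>0$.

The map $m\mapsto t_2$ is injective, with derivative $t_2/\sigma_2$ of absolute value $S$. By \eqref{e:Z1}, $\Delta$ has at most two zeros in $|s|\le p$. The coefficients $b_i$ of $\Phi_1'-\Phi_2'$ thus satisfy $|b_i|\le p^{2-i}\max_{j\le2}|b_j|$ for $i\ge3$. Since $|1/(i+1)|\le p^{i-3}$ for $i\ge3$, the family is admissible.

Let $\delta=\|\Phi_1-\Phi_2\|$. On $|s|\le1$ we have $|\Delta|\ll P\delta$, and $t_2$ covers a disc of radius $\gg S/(PR)$. Comparing the suprema of \eqref{e:Z1} and \eqref{e:Z2} gives
$$\Big(\frac S{PR}\Big)^2|k_1-k_2|\ll P\delta\max(1/S,\delta).$$
Put $\Lambda=P^3R^2S^{-3}$. If $\delta\le1/S$, we get $|k_1-k_2|\ll\Lambda\delta$. If $\delta>1/S$, this holds trivially, because $PR\ge S^2$ gives $\Lambda\ge S$. The numbers $k$ are distinct modulo $q$. So for $R'\le q/R$, a class modulo $R'$ contains $O(q\Lambda/R')$ members. This proves (3).

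\subsection{Proof of part (4)}
The numbers $m_\pm$ lie in $\Z_p$ and differ by a unit, so we may assume that $m_+$ is a unit. Let $S$ be the largest power of $p$ with $S^3\le cq$, and put $m_*=m_++S^2(m_+-m_-)$. This point has type $(1,S)$, and $(m_*-m_+)(m_*-m_-)$ is a square. So \eqref{e:crit} has two solutions $t_\pm\in\Z_p^\times$, with $|t_+-t_-|=1/S$.

By \eqref{e:mom}, the derivative of the difference of the two phases has absolute value $1/(p^2S)$ throughout $|s|<p^2$. As $p^2S<q/S^2$, the two terms of $U$ are orthogonal on the disc. The mean of $|U|^2$ over the disc is therefore $2S\gg q^{1/3}$. This completes the proof of Proposition \ref{p:local}.\qed

\section{An application to compact surfaces}

\subsection{The setup and the main result}
Let $D$ be as in Theorem B, and put $[G]=D^\times\A^\times\backslash D^\times(\A)$. Fix an automorphic form $\phi$ on $D^\times(\A)$ of fixed weight that generates an infinite-dimensional irreducible unitary representation and is invariant under $\GL_2(\Z_p)$. Let $\pi$ be the component at $p$. For $v\in\pi$ define $\phi_v$ as before, with $\phi$ corresponding to the spherical vector that equals $1$ on $\Z_p^\times$.

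Here $E$ is split, $\Theta$ is unramified and $\theta=0$, so the good characters are the primitive ones. We use Proposition \ref{p:local} only for $p\mid y$. In that case only the values of $\Theta$ on units enter, so $\Theta$ need not be unitary. The forms $\phi_{v_\chi}$ have a common $L^2$-norm independent of $q$, and the same sup-norms as the twisted newforms. Theorem B thus follows from the next statement.

\begin{theorem}\label{t:compact}
We have $\sum_\chi\sup|\phi_{v_\chi}|^6\ll q^{2+\eps}$, where $\chi$ runs over the primitive characters modulo $q$.
\end{theorem}

The following lemma takes the place of Proposition \ref{p:sixth}.

\begin{lemma}\label{l:horo}
For a power $X\ge p$ of $p$, let $\phi_X$ be the form attached to $v=\mathbf 1_{1+X\Z_p}$. Then $\int_{[G]}|\phi_X|^6\ll X^{-3+\eps}$.
\end{lemma}

\begin{proof}
We have $\phi_X(g)=\E_t\,e_X(-t)\phi(gn(t/X))$. Fix $K$ with $C_K\le K^\eps$, and let $X\ge K^4$. Let $\phi_{X,i}$ be the same average taken over $t\equiv i\pmod K$. Then $|\phi_{X,i}(g)|=|\phi_{X/K}(gn(i/X))|$.

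For $a,b\in\Z_p$ put
$$g_{a,b}=\begin{pmatrix}1+aX/K^2&0\\-bX^2/K^2&1\end{pmatrix},\qquad r=t\,\frac{1+aX/K^2}{1-bXt/K^2}.$$
Then $g_{a,b}\,n(t/X)\in n(r/X)\GL_2(\Z_p)$. The map $t\mapsto r$ is an isometry of $\Z_p$ that preserves each class modulo $K$, and $e_X(-t)=e_X(-r)e_{K^2}(ar+br^2)$. So $\phi_{X,i}(gg_{a,b})$ is the function $F_i(a,b)$ of Proposition \ref{p:dec} for $\gamma(r)=e_X(-r)\phi(gn(r/X))$.

Apply \eqref{e:dec} and H\"older's inequality, and integrate over $g$. By the invariance of the measure,
$$\int_{[G]}|\phi_X|^6\le C_KK^{-3}\int_{[G]}|\phi_{X/K}|^6.$$
The lemma follows by iteration, as $\phi$ is bounded.
\end{proof}

\subsection{The proof of Theorem \ref{t:compact}}
Put
$$\mathcal M_\chi(g)=\sup_{x,y\in p\Z_p}|\phi_{v_\chi}(g\,n(x)wn(y))|.$$
Modulo the diagonal subgroup, the matrices here are exactly the elements of $\GL_2(\Z_p)$ that are antidiagonal modulo $p$. So $\mathcal M_\chi$ is invariant under a compact open subgroup of the finite adelic points of $D^\times$ that does not depend on $q$. As $[G]$ is compact, elliptic regularity at the infinite place gives $\sup|\phi_{v_\chi}|^6\ll\int_{[G]}\mathcal M_\chi^6$.

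For $p\mid y$ the function $U$ is supported on the units, which have type $(1,1)$. Treat each disc $m_*+p^2\Z_p$ separately. Let $T$ be the least even power of $p$ with $T^3\ge q$. For $0\le s<T^3$ put $c_s=\phi_v(g)$, where $v$ is the indicator function of $q^{-1}(m_*+p^2s+p^2T^3\Z_p)$. By Proposition \ref{p:local}(2), (3) and Corollary \ref{c:max}, the disc contributes to $\sum_\chi\mathcal M_\chi(g)^6$ at most a constant times
$$q^{1+\eps}T^6\,\E_{0\le t<T}\,\E_{a,b}\Big|\sum_jc_{t+Tj}\,e_{T^2}(aj+Tbj^2)\Big|^6.$$

Write $a=a_0+Ta_1$ and apply \eqref{e:dec} in $(a_1,b)$ with $K=T^{1/2}$. At the cost of a factor $T^{3/2+\eps}$, this restricts $j$ to a class modulo $T^{1/2}$, averaged over the classes. On such a class the phase is linear in $j$. The inner sum is then a unimodular multiple of a right translate of $\phi_X$, with $X=p^2T^{3/2}$. Integrating over $g$ and using Lemma \ref{l:horo}, we obtain
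$$\sum_\chi\sup|\phi_{v_\chi}|^6\ll q^{1+\eps}\,T^6\cdot T^{3/2}\cdot T^{-9/2}\ll q^{2+\eps}.\qed$$

\end{document}
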